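# Universal completions of the discrete series of $\mathrm{GL}_2(\mathbb Q_p)$ and coherent sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a locally algebraic discrete series representation of $\mathrm{GL}_2(\mathbb Q_p)$ with unitary central character, other than a twist of the smooth Steinberg representation. Its universal unitary completion $\hat\pi$ generates an abelian category under closed subquotients and extensions. We prove that this category is equivalent to that of coherent sheaves on the total space of $\mathscr O_{\mathbf P^1}(-1)^{\oplus2}$ supported on the zero section, compatibly with all Ext groups. There is no restriction on $p$ or on the weight. The exact sequence of Pan and Pei, known for supercuspidal $\pi$ in Hodge–Tate weights $0,1$, is the image of $0\to\mathscr O\to\mathscr O(1)\to\mathscr O/\mathfrak m_x\to0$. As an application, we determine all closed subrepresentations of $\hat\pi$.

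## 1. Introduction

### 1.1. The $p$-adic local Langlands correspondence

Let $G=\mathrm{GL}_2(\mathbb Q_p)$ and let $L$ be a finite extension of $\mathbb Q_p$. The $p$-adic local Langlands correspondence $V\mapsto\mathbf\Pi(V)$ of [Co2, CDP] attaches admissible unitary Banach representations of $G$ to two-dimensional Galois representations. Paškūnas [Pa] and Paškūnas–Tung [PT] described the admissible representations of finite length in terms of modules over deformation rings. The categorical program [EGH] predicts that non-admissible representations correspond to sheaves with support of positive dimension. For $p\ge5$, Dotto, Emerton and Gee [DEG2] have embedded the derived category of smooth $p$-power torsion representations into a derived category of sheaves on a formal stack of $(\varphi,\Gamma)$-modules.

In characteristic zero, the basic non-admissible examples are universal unitary completions. Throughout, we fix
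$$\pi=\pi^{\rm sm}\otimes W,\qquad W=\mathrm{Sym}^kL^2\otimes(\chi\circ\det),$$
with $\chi$ locally algebraic. We assume that the central character $\zeta$ of $\pi$ is unitary and that one of the following holds.

- **(cusp)** $\pi^{\rm sm}=\mathrm{LL}(M)$ is the supercuspidal representation attached to a $(\varphi,N,\mathcal G_{\mathbb Q_p})$-module $M$, the character $\chi$ is algebraic, and $k\ge0$. We put $E=M_{\rm dR}$.
- **(sp)** $\pi^{\rm sm}=\mathrm{St}$ and $k\ge1$. We put $E=\mathrm{Hom}_{\rm cont}(\mathbb Q_p^\times,L)$.

Only the twists of $\mathrm{St}$ itself are left out of the discrete series. They have to be, since their completions are admissible and irreducible.

Let $\mathbf P\cong\mathbf P^1_L$ be the scheme of lines in $E$. A line $\mathscr L$, defined over a finite extension of $L$, determines a potentially semistable representation $V_{\mathscr L}$. In case (cusp), $\mathscr L$ is the Hodge filtration. In case (sp) it is the $\mathscr L$-invariant, and the line spanned by $v_p$ gives a twist of a crystalline representation. We put $\Pi_{\mathscr L}=\mathbf\Pi(V_{\mathscr L})$. For a closed point $x\in\mathbf P$ with residue field $L_x$, we write $\Pi_x$ for the corresponding $L_x$-representation, regarded over $L$.

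### 1.2. Generalization of the exact sequence of Pan and Pei

In case (cusp) with $k=0$ there is an exact sequence
$$0\to\widehat{\mathrm{LL}(M)}\to\Omega^1[M]^{\mathrm b,*}\to\Pi_{\mathscr L}\to0,$$
whose middle term is dual to a space of bounded differential forms on a covering $\Sigma_n$ of the Drinfeld half-plane. This is due to Pan [Pan] for the first covering, and it is the first main theorem of Pei [Pei] for all coverings. We extend it to all weights and to the special series.

**Theorem 1.2.1** (Propositions 3.1.2 and 3.2.2, Corollary 5.2.1). *There are a unitary Banach representation $\Omega$ and a morphism $a:E\otimes\hat\pi\to\Omega$ such that every line $\mathscr L$ gives, over its field of definition, an exact sequence*
$$0\to\mathscr L\otimes\hat\pi\xrightarrow{\ a\ }\Omega\to\Pi_{\mathscr L}\to0.\tag{1}$$
*Up to a scalar, this is the only non-split extension of $\Pi_{\mathscr L}$ by $\hat\pi$ with central character $\zeta$. In case (cusp), $\Omega=\Omega^1_k[M]^{\mathrm b,*}$ is dual to the bounded forms of weight $k+2$ on $\Sigma_n$ of type $\mathrm{JL}(M)$.*

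### 1.3. From sheaves to representations

In case (cusp) with $k=0$, Pei also defines a functor from representations to sheaves on $\mathbf P$ and evaluates it on the terms of (1). Our main result describes the whole category in which (1) lives.

Let $\mathscr B$ be the category of unitary Banach representations of $G$ with central character $\zeta$ whose reduction is finitely generated. Let $\mathscr C\subset\mathscr B$ be the full subcategory of objects all of whose irreducible quotients are among the $\Pi_x$.

Let $\mathbf Y$ be the total space of $\mathscr O_{\mathbf P}(-1)^{\oplus2}$, which is the Grothendieck–Springer resolution of $\mathfrak{sl}_2$. Let $\mathrm{Coh}_{\mathbf P}(\mathbf Y)$ be the category of coherent sheaves on $\mathbf Y$ supported set-theoretically on the zero section.

**Theorem 1.3.1** (Proposition 4.2.2, Theorem 4.4.1). *The category $\mathscr C$ is generated by $\hat\pi$ under closed subquotients and extensions. There is an $L$-linear equivalence of abelian categories*
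$$\Psi:\mathrm{Coh}_{\mathbf P}(\mathbf Y)\xrightarrow{\ \sim\ }\mathscr C$$
*with the following properties.*

(i) *It sends $\mathscr O_{\mathbf P}$, $\mathscr O_{\mathbf P}(1)$ and $\mathscr O_{\mathbf P}/\mathfrak m_x$ to $\hat\pi$, $\Omega$ and $\Pi_x$.*

(ii) *It identifies $\mathrm{Coh}(\mathbf P)$ with the category of closed subquotients of the $\hat\pi^{\oplus n}$.*

(iii) *It induces isomorphisms $\mathrm{Ext}^i_{\mathbf Y}(F,F')\cong\mathrm{Ext}^i_G(\Psi F,\Psi F')$ for all $i$.*

The groups $\mathrm{Ext}^i_G$, taken with fixed central character, are defined in §2.1. The key step is the next theorem. Its first part expresses the properness of $\mathbf P$, and its second part determines the normal bundle of $\mathbf P$.

**Theorem 1.3.2** (Theorem 3.3.4, Proposition 3.4.1).

(i) *For all $X\in\mathscr B$ and all $i$, the space $\mathrm{Ext}^i_G(X,\hat\pi)$ is finite-dimensional.*

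(ii) *$\mathrm{Ext}^i_G(\hat\pi,\hat\pi)$ is $L$ for $i=0,3$, and is zero otherwise.*

**Remark 1.3.3.** (i) In case (cusp), $\mathrm{End}_G(\hat\pi)=L$ is proved in [CDN], and the vanishing of $\mathrm{Ext}^1$ for $k=0$ in [Pei]. A remark in [Pei, §4.8] asserts vanishing in every positive degree; this fails in degree $3$.

(ii) Our normalization of the sheaves differs from Pei's by a twist by $\mathscr O(1)$. The functor $\Psi$ depends on choices. We neither use the functor of [DEG2] nor compare $\Psi$ with it.

(iii) The Grothendieck–Springer resolution is known as a local model on the Galois side [BHS, Wu]. For locally analytic representations, Li, Su and Wu [LSW] prove finiteness and duality for Ext groups and announce a description of the derived category. Our statements concern the abelian category of Banach representations, most of whose objects are not admissible.

### 1.4. Closed subrepresentations of $\hat\pi$

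Pei's application is a classification of the proper quotients of $\hat\pi$ in case (cusp) with $k=0$. We obtain this in all cases, together with a classification of the subrepresentations up to isomorphism.

**Theorem 1.4.1** (§5.1).

(i) *The nonzero closed subrepresentations $N_D$ of $\hat\pi$ are in bijection with the effective divisors $D=\sum n_xx$ on $\mathbf P$. One has $\hat\pi/N_D=\bigoplus_x\Pi_{x,n_x}$, where $\Pi_{x,n}$ is uniserial with $n$ constituents $\Pi_x$.*

(ii) *One has $N_D\cong N_{D'}$ if and only if $\deg D=\deg D'$. Every closed subrepresentation of $\hat\pi^{\oplus n}$ is isomorphic to a direct sum of at most $n$ of the $N_D$.*

(iii) *A nonzero vector of $\hat\pi$ has nonzero image in all but finitely many $\Pi_x$.*

## Notation

The field $L$ has ring of integers $\mathscr O_L$, uniformizer $\varpi$ and residue field $\kappa$. We take it large enough for the types and twists used below to be defined.

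We write $K=\mathrm{GL}_2(\mathbb Z_p)$, and $Z$, $B$ for the centre and the upper triangular subgroup of $G$. We put
$$t=\begin{pmatrix}p&0\\0&1\end{pmatrix},\qquad u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \Gamma_0(p^n)=K\cap t^{-n}Kt^n.$$
Let $K_n$ be the principal congruence subgroup of level $p^n$ in $\mathrm{SL}_2(\mathbb Z_p)$. For $n\ge2$ it is a uniform group of dimension $3$, and it embeds in $G/Z$ as an open subgroup.

For a unitary Banach representation $X$, we denote by $X^+$ a stable open bounded lattice and put $\bar X=X^+/\varpi$. A hat denotes the universal unitary completion, and $\mathrm{ind}$ denotes compact induction.

## 2. Preliminaries

### 2.1. Residually finitely generated representations

Let $\mathscr A$ be the category of smooth representations of $G$ with central character $\zeta$ on torsion $\mathscr O_L$-modules. For a Serre weight $\sigma$, we use the following results of Barthel–Livné and Breuil [BL, Br1], recalled for all $p$ in [CDN, §§1–2].

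- The endomorphism ring of $\mathrm{ind}_{KZ}^G\sigma$ is $\kappa[T]$, and $\mathrm{ind}_{KZ}^G\sigma$ is free over it.
- Every nonzero subrepresentation contains $f(T)\,\mathrm{ind}_{KZ}^G\sigma$ for some $f\ne0$, and the cokernel of $f(T)$ has finite length.
- Over $\bar\kappa$, these cokernels have infinitely many distinct constituents as $f$ varies.

A finitely generated object of $\mathscr A$ is a successive extension of quotients of such inductions. It is therefore noetherian (compare [DEG1]), and it has finite length in the Serre quotient by the objects of finite length. We call this length its *rank*. For $X\in\mathscr B$, let $\mathrm{rk}\,X$ be the rank of $\bar X$. It does not depend on $X^+$, since any two lattices are commensurable.

**Proposition 2.1.1** (compare [Pei, §4.1]). *The category $\mathscr B$ is stable under closed subquotients, and its morphisms have closed image. Thus $\mathscr B$ is abelian, and $\mathrm{rk}$ is additive.*

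*Proof.* The first assertion follows from the noetherian property. It remains to see that a morphism $f:X\to X'$ with dense image is onto. Choose $X^+$ to contain finitely many vectors whose images lie in $X'^+$ and generate $\bar X'$. Then $X'^+\subset f(X^+)+\varpi X'^+$, and successive approximation gives $X'^+\subset f(X^+)$. ∎

Let $\mathscr B^{\rm fl}$ be the subcategory of objects of rank $0$. By [CDP], these are the admissible representations of finite length.

Let $J\supset Z$ be an open subgroup, compact modulo $Z$. Let $\sigma$ be a finite-dimensional continuous representation of $J$ with central character $\zeta$. Then $\widehat{\mathrm{ind}}_J^G\sigma$ is the completion along $\mathrm{ind}_J^G\sigma^+$, and it lies in $\mathscr B$. Its nonzero subobjects have positive rank. Indeed, it is a direct summand of a completed induction from $KZ$, and nonzero subrepresentations of inductions of Serre weights have infinite length.

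Let $\mathscr A_L$ be the quotient of $\mathscr A$ by the objects killed by a power of $p$. The functor $X\mapsto X/X^+$ from $\mathscr B$ to $\mathscr A_L$ is exact and fully faithful, and its image is stable under extensions, as one sees by taking Tate modules. We put
$$\mathrm{Ext}^i_G(X,X')=\mathrm{Ext}^i_{\mathscr A_L}(X/X^+,X'/X'^+)=\mathrm{Ext}^i_{\mathscr A}(X/X^+,X'/X'^+)[1/p].$$
For $i=0,1$ these are the morphisms and the extensions in $\mathscr B$. These groups commute with finite extensions of $L$. Frobenius reciprocity gives
$$\mathrm{Ext}^i_G(\widehat{\mathrm{ind}}_J^G\sigma,X)=H^i(J/Z,\sigma^*\otimes X),\tag{2}$$
where the right side is continuous cohomology.

### 2.2. Block theory after Paškūnas

**Proposition 2.2.1.** *Let $X\in\mathscr B$ and $\Pi\in\mathscr B^{\rm fl}$.*

(i) *The space $\mathrm{Ext}^i_G(X,\Pi)$ is finite-dimensional. If $i\ge1$, it maps to zero under some embedding $\Pi\hookrightarrow\Pi'$ in $\mathscr B^{\rm fl}$.*

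(ii) *If $X\ne0$, then $X$ has a simple quotient in $\mathscr B^{\rm fl}$. If $\mathrm{rk}\,X>0$, it has infinitely many non-isomorphic ones.*

*Proof.* We may extend scalars and work in one block $\mathfrak B$ of absolutely irreducible mod $p$ representations. Let $\mathbf J$ be the injective envelope of $\bigoplus_{\tau\in\mathfrak B}\tau$ among locally admissible representations, and put $\mathcal E=\mathrm{End}_G(\mathbf J)$. We use three facts.

- $\mathbf J$ is injective in $\mathscr A$ [Pa, Proposition 5.16].
- $\mathrm{Hom}_G(-,\mathbf J)$ is an anti-equivalence from the block to pseudocompact $\mathcal E$-modules (Gabriel; see [Pa]).
- $\mathcal E$ is finite over its centre $\mathcal Z$, which is a complete noetherian local $\mathscr O_L$-algebra with residue field $\kappa$ [PT, §1].

Thus $\mathsf m(\Pi)=\mathrm{Hom}_G(\Pi/\Pi^+,\mathbf J)[1/p]$ defines an anti-equivalence from the $\mathfrak B$-part of $\mathscr B^{\rm fl}$ to finite-dimensional $\mathcal E[1/p]$-modules. Put
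$$\mathsf M=\varprojlim_n\mathrm{Hom}_G(X^+/\varpi^n,\mathbf J)^\vee .$$
This is a compact right $\mathcal E$-module without $\varpi$-torsion. It is finitely generated, because $\mathrm{Hom}_G(\bar X,\mathrm{soc}\,\mathbf J)$ is finite. It is nonzero exactly when $\bar X$ has a subquotient in $\mathfrak B$.

Resolve $\Pi/\Pi^+$ by finite sums of copies of $\mathbf J$. Since $\mathrm{Hom}_G(X/X^+,\mathbf J)=\mathrm{Hom}^{\rm cont}_{\mathscr O_L}(\mathsf M,\mathscr O_L)$, we get
$$\mathrm{Ext}^i_G(X,\Pi)=\mathrm{Tor}_i^{\mathcal E[1/p]}\big(\mathsf M[1/p],\mathsf m(\Pi)\big)^*.$$
This space is finite-dimensional. Let $\mathfrak a$ be the annihilator of $\mathsf m(\Pi)$ in $\mathcal Z[1/p]$, and write $\mathsf m(\Pi)$ as a quotient of $(\mathcal E[1/p]/\mathfrak a)^d$. By the Artin–Rees lemma, the surjection from $(\mathcal E[1/p]/\mathfrak a^n)^d$ induces zero on $\mathrm{Tor}_i$ for $i\geq1$ and $n\gg0$. This proves (i).

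If $\mathsf M\neq0$, then $\mathsf M[1/p]$ has nonzero reduction modulo some maximal ideal of $\mathcal Z[1/p]$. The formula with $i=0$ then gives a simple quotient of $X$ in the block $\mathfrak B$. This happens for some block if $X\neq 0$. Since blocks are finite, it happens for infinitely many blocks over $\bar\kappa$ if $\mathrm{rk}\,X>0$. ∎

### 2.3. Stalks

The $V_{\mathscr L}$ are absolutely irreducible and pairwise non-isomorphic. By [Co2, CDP] the same holds for the $\Pi_{\mathscr L}$, and the description of their locally algebraic vectors gives
$$\dim\mathrm{Hom}_G(\hat\pi,\Pi_{\mathscr L})=1.\tag{3}$$

Let $\mathscr B_x\subset\mathscr B^{\rm fl}$ consist of the objects all of whose constituents are $\Pi_x$. For a rational point $x$, Paškūnas and Tung [PT, §§1 and 6] prove, for all $p$, that $\mathscr B_x$ is a direct factor of $\mathscr B^{\rm fl}$. They also prove that it is equivalent to the category of modules of finite length over the fixed-determinant deformation ring $R_x$ of $V_x$. By Tate duality and the Euler characteristic formula, $R_x$ is regular of dimension $3$.

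For an arbitrary closed point $x$, the category $\mathscr B_x$ is that of modules of finite length over a complete local algebra $R_x$ with residue field $L_x$. Over a Galois extension containing $L_x$, this algebra becomes the basic algebra $\prod_{x'\mid x}R_{x'}$. So $R_x$ is again commutative and regular of dimension $3$, and $\mathscr B_x$ is again a direct factor. Write $\iota_x$ for the covariant equivalence from modules to $\mathscr B_x$.

**Proposition 2.3.1.** *There is an exact functor $X\mapsto X_x$ from $\mathscr B$ to finitely generated $R_x$-modules such that, for $N$ of finite length, $(\iota_xN)_x=N$ and*
$$\mathrm{Ext}^i_G(X,\iota_xN)\cong\mathrm{Ext}^i_{R_x}(X_x,N).\tag{4}$$
*For $i\leq1$ the isomorphism is induced by this functor. The category $\mathscr C$ is a Serre subcategory of $\mathscr B$, and an object of $\mathscr C$ whose stalks $X_x$ all vanish is zero.*

*Proof.* Write the injective hull of $L_x$ as a union of modules $N_n$ of finite length. Let $X_x$ be the Matlis dual of $\varinjlim\mathrm{Hom}_G(X,\iota_xN_n)$. By Proposition 2.2.1(i), it is finitely generated and exact in $X$. Formula (4) holds for $i=0$ by construction. It then holds for all $i$, because both sides are effaceable $\delta$-functors of $N$.

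Suppose that a subobject of $X$ maps onto a simple object $\Pi$ which is not one of the $\Pi_x$. By Proposition 2.2.1(i), this map extends to $X\to\Pi'$ for some $\Pi'\supset\Pi$ in $\mathscr B^{\rm fl}$. We may discard the components of $\Pi'$ in the $\mathscr B_x$, so $X\notin\mathscr C$. Hence $\mathscr C$ is a Serre subcategory. The last assertion follows from Proposition 2.2.1(ii). ∎

Consequently, exactness and equality of morphisms in $\mathscr C$ can be checked on stalks.

## 3. Banach representations of $G$

### 3.1. The exact sequence in the supercuspidal case

Let $\Omega^1_k[M]$ be the $\mathrm{JL}(M)$-part of the space of sections of the equivariant line bundle $\mathscr O(k+2)$ on $\Sigma_n$, for $n$ large, twisted by the appropriate character of $G$. For $k=0$ this is $\Omega^1[M]$.

The Breuil–Strauch conjecture is proved in [DL] for $k=0$, and follows in all weights from [Co3]; see [Va, §11]. It provides an embedding $E\otimes\pi\hookrightarrow\Omega^1_k[M]^*$ such that
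$$\Omega^1_k[M]^*/(\mathscr L\otimes\pi)\cong\Pi_{\mathscr L}^{\rm an}\quad\text{for every }\mathscr L.\tag{5}$$

**Lemma 3.1.1.** *The representation $\Omega^1_k[M]^*$ has a universal unitary completion $\Omega$. It lies in $\mathscr B$, and its dual is the space $\Omega^1_k[M]^{\rm b}$ of $G$-bounded vectors.*

*Proof.* Put $F=\Omega^1_k[M]$. This is a nuclear Fréchet space, so $F^*$ is of compact type. Choose an affinoid of $\Sigma_n$ whose translates form an admissible covering, and let $\|\cdot\|$ be the associated supremum seminorm on $F$. Its translates define the topology of $F$.

Let $S\subset F^*$ be the set of linear forms bounded by $\|\cdot\|$, and put $\Lambda=\sum_ggS$. By Hahn–Banach, a form bounded by a finite maximum $\max_i\|g_i^{-1}\cdot\|$ lies in $\sum_ig_iS$. Hence $\Lambda$ absorbs all bounded sets and is open.

Since $S$ is bounded, every open $G$-stable lattice contains a multiple of $\Lambda$. The completion along $\Lambda$ is therefore universal, and its dual is $F^{\rm b}$. Bounded subsets of $F^*$ are precompact, so $S$ has finite image in $\Lambda/\varpi\Lambda$. This image generates $\Lambda/\varpi\Lambda$ under $G$. ∎

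**Proposition 3.1.2.** *The morphism $a:E\otimes\hat\pi\to\Omega$ obtained by completion makes (1) exact for every $\mathscr L$.*

*Proof.* By [CD, Théorème 0.2], the universal completion of $\Pi^{\rm an}_{\mathscr L}$ is $\Pi_{\mathscr L}$. Images in $\mathscr B$ are closed, so (5) shows that the cokernel of $\mathscr L\otimes\hat\pi\to\Omega$ is $\Pi_{\mathscr L}$.

For injectivity we follow the idea of [Pei, §4.7]. Let $X\subset\hat\pi$ be the kernel. For $\mathscr L'\ne\mathscr L$, the composite $\mathscr L\otimes\hat\pi\to\Omega\to\Pi_{\mathscr L'}$ is nonzero by (5), and it kills $X$.

Let $\mathbf V_{\mathfrak B}$ denote $\mathfrak B$-adic completion followed by Colmez's functor. It is exact [CDN, §2]. By [CDN, Théorème 0.1], the module $\mathbf V_{\mathfrak B}(\hat\pi)$ is free of rank $2$ over $R=\mathrm{End}_G(\pi_{\mathfrak B})$. By the same theorem, $R$ is the ring of bounded analytic functions on an open subset of the projective line, and the specializations of $\mathbf V_{\mathfrak B}(\hat\pi)$ are the $V_{\mathscr L'}$ belonging to $\mathfrak B$.

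By (3), $R$ acts on $\mathrm{Hom}_G(\pi_{\mathfrak B},\Pi_{\mathscr L'})$ through a character. So the specialization map is the one induced by $\hat\pi\to\Pi_{\mathscr L'}$. The elements of $\mathbf V_{\mathfrak B}(X)$ thus vanish at all points but at most one, and hence $\mathbf V_{\mathfrak B}(X)=0$. This holds for every block, over every finite extension of $L$.

If $X$ were nonzero, it would have positive rank, because $\pi$ is a compact induction. By Proposition 2.2.1(ii), it would have an infinite-dimensional simple quotient. Colmez's functor does not kill such a quotient, which is a contradiction. ∎

### 3.2. The exact sequence in the special case

Let $\eta$ be the character of $B$ which is a quotient of $W$, and put $r=k/2$. Let
$$W\subset S_{\rm an}\subset S_r\subset S_0,$$
where the last three spaces are the locally analytic, class $\mathcal C^r$, and continuous inductions of $\eta$ from $B$ to $G$. We use the following results.

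- **(S1)** The universal completions of $\pi$ and of $S_{\rm an}/W$ are both $S_r/W$ [Br2, Br3].
- **(S2)** Breuil [Br2] defines extensions $0\to S_{\rm an}/W\to\Sigma(\lambda)\to W\to0$, depending linearly on $\lambda\in E$. For $\lambda\ne0$, the universal completion of $\Sigma(\lambda)$ is $\Pi_{L\lambda}$ [Co1, Co2].
- **(S3)** For an unramified principal series tensored with an algebraic representation, with distinct Frobenius eigenvalues and irreducible crystalline parameter, the universal completion is admissible and irreducible. This includes the reducible principal series generated by its spherical vector [BB].

We work on the Bruhat–Tits tree, with harmonic cocycles as in [Te, Br2]. Let $v_0$ be the vertex fixed by $KZ$. A $KZ$-invariant norm on $W$ gives, by translation, a norm $|\cdot|_v$ for each vertex $v$.

Let $C^0$ and $C^1$ be the spaces of finitely supported $W$-valued functions on vertices, and of such alternating functions on oriented edges. Both are compact inductions. Their completions $\hat C^0$ and $\hat C^1$ consist of the functions tending to $0$ for these norms. Writing $e^-$ and $e^+$ for the source and target of $e$, put
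$$df(e)=f(e^+)-f(e^-),\qquad \partial c(v)=\sum_{e^+=v}c(e).$$
Then $C^1/dC^0=\pi$ and $C^0/\partial C^1=W$.

By (S3), the cokernel of $\partial d$ on $\hat C^0$ lies in $\mathscr B^{\rm fl}$. Its kernel therefore has rank $0$, and so vanishes. Moreover $\hat W=0$, because $W$ is irreducible and $t$ has a non-unit eigenvalue on it. We obtain exact sequences in $\mathscr B$, the second of which defines $\mathrm{Har}$:
$$0\to\hat C^0\xrightarrow{d}\hat C^1\to\hat\pi\to0,\qquad 0\to\mathrm{Har}\to\hat C^1\xrightarrow{\partial}\hat C^0\to0.\tag{6}$$
In particular $\mathrm{rk}\,\mathrm{Har}=\mathrm{rk}\,\hat\pi$.

**Lemma 3.2.1.** *Let $0\to X\to X'\to W\to0$ be an extension of Banach representations with central character $\zeta$, with $X$ unitary. It defines a morphism $\theta:\mathrm{Har}\to X$, linear in the extension class and compatible with pushouts. One has $\theta=0$ if and only if the extension splits.*

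*Proof.* Choose a linear section $s:W\to X'$ and elements $g_v$ with $g_vv_0=v$. Put $s_v=g_vsg_v^{-1}$. The maps $hsh^{-1}-s:W\to X$ are uniformly bounded for $h$ in a set which is compact modulo $Z$. Hence
$$\tilde\theta(c)=\sum_e(s_{e^+}-s_{e^-})\,c(e),$$
summed over unoriented edges, defines a continuous map $\hat C^1\to X$. Let $\theta$ be its restriction to $\mathrm{Har}$.

Call a family of linear maps $\tau_v:W\to X$ bounded if $\|\tau_vw\|\le C|w|_v$ for some constant $C$. Replacing $s_v$ by $s_v+\tau_v$ changes $\tilde\theta(c)$ by $\sum_v\tau_v\,\partial c(v)$, so it does not change $\theta$. A change of $s$ or of the $g_v$ has this form, and so does translation of the family $(s_v)$ by an element of $G$. Thus $\theta$ is canonical and equivariant, and it vanishes if the extension splits. Linearity and compatibility with pushouts follow from the formula.

Conversely, suppose that $\theta=0$. Then $\tilde\theta$ factors continuously through $\partial$. So there is a bounded family $(\tau_v)$ such that $s'=s_v-\tau_v$ is independent of $v$. For $g\in G$, the constant family $gs'g^{-1}-s'$ is bounded. It defines a continuous map on $\hat C^0$ which kills $\partial\hat C^1=\hat C^0$. Hence $s'$ is equivariant. ∎

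Push $\Sigma(\lambda)$ out along $S_{\rm an}/W\to\hat\pi$ and apply the lemma. This gives $\theta_\lambda:\mathrm{Har}\to\hat\pi$, linear in $\lambda$, and hence a morphism $\mathrm{Har}\to E^*\otimes\hat\pi$. Let $\Omega$ be its cokernel. Identify $E$ with $E^*$ by a symplectic form, so that $\mathscr L$ corresponds to $\mathscr L^\perp$. Let $a:E\otimes\hat\pi\to\Omega$ be the projection.

**Proposition 3.2.2.** *The sequence (1) is exact for every $\mathscr L$.*

*Proof.* Let $\lambda$ span $\mathscr L$. The map $\mathscr L\otimes\hat\pi\to\Omega$ has the same kernel and cokernel as $\theta_\lambda$.

By the lemma, a morphism from $\hat\pi$ to a unitary representation kills the image of $\theta_\lambda$ if and only if its restriction to $S_{\rm an}/W$ extends to $\Sigma(\lambda)$. Such an extension is unique, since $\hat W=0$. By (S1) and (S2), the cokernel of $\theta_\lambda$ is therefore $\Pi_{\mathscr L}$.

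Since $\mathrm{rk}\,\mathrm{Har}=\mathrm{rk}\,\hat\pi$, the kernel has rank $0$. It is contained in $\hat C^1$, so it vanishes. ∎

### 3.3. Almost admissibility of $\hat\pi$

Consider families $(H_A)_A$ of $\mathscr O_L$-modules, indexed by the finite smooth representations $A$ of $KZ$ with central character $\zeta$. Call such a family *negligible* if there is one integer $c$ for which all the $\varpi^cH_A$ are finite. Negligible families form a Serre subcategory.

Let $X$ be a unitary Banach representation of $KZ$ with central character $\zeta$. Let $\mathbf H^i(X)$ be the image, in the quotient category, of the family $\mathrm{Ext}^i_{KZ,\zeta}(A,X/X^+)$. The $\mathbf H^i$ form an $L$-linear $\delta$-functor, independent of the choice of lattices.

**Definition 3.3.1.** We call $X$ *almost admissible* if $\mathbf H^i(X)=0$ for all $i$.

Admissible representations are almost admissible, since all the groups in question are then finite.

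**Lemma 3.3.2.** *If $X'\in\mathscr B$ is almost admissible, then $\mathrm{Ext}^i_G(X,X')$ is finite-dimensional for all $X\in\mathscr B$ and all $i$.*

*Proof.* A finitely generated $\tau\in\mathscr A$ is a quotient of some $\mathrm{ind}_{KZ}^GA$, with finitely generated kernel. By induction on $i$, there is an integer $c=c(i)$ such that $\varpi^c\mathrm{Ext}^i_{\mathscr A}(\tau,X'/X'^+)$ is finite for all such $\tau$.

Put $H=\mathrm{Ext}^i_{\mathscr A}(X/X^+,X'/X'^+)$. Multiplication by $\varpi^{c+1}$ on $X/X^+$ gives an injection
$$H/\varpi^{c+1}H\hookrightarrow\mathrm{Ext}^i_{\mathscr A}(X^+/\varpi^{c+1},X'/X'^+).$$
So $\varpi^cH/\varpi^{c+1}H$ is finite.

For an injective object $\mathbf I$, the module $\mathrm{Hom}_{\mathscr A}(X/X^+,\mathbf I)$ is $\varpi$-adically complete. Hence $H$ and $\varpi^cH$ are derived $\varpi$-complete. By Nakayama's lemma for such modules, $\varpi^cH$ is finitely generated over $\mathscr O_L$. ∎

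Let $\sigma$ be a finite-dimensional continuous representation of $Z\Gamma_0(p)$ with central character $\zeta$. Put
$$\mathbf S(\sigma)=\widehat{\bigoplus_{n\ge1}}\ \mathrm{ind}_{t^nZ\Gamma_0(p^n)t^{-n}}^{KZ}\,({}^{t^n}\!\sigma),$$
where all the norms come from one stable lattice $\sigma^+$.

**Lemma 3.3.3.** *If $u$ fixes no nonzero vector of $\sigma$, then $\mathbf S(\sigma)$ is almost admissible.*

*Proof.* Put $\delta=\det(u-1\mid\sigma)\neq0$ and $\Gamma_n=t^{-n}K_nt^n$. The group $\Gamma_n$ is normal in $Z\Gamma_0(p^n)$ and contains $u$. Each of its elements is congruent modulo $p^n$ to a power of $u$. We claim that $\delta$ kills $H^*(\Gamma_n,\sigma/\sigma^+)$ for all large $n$.

Let $Q=\sigma^+/\varpi\delta\sigma^+$. Choose $m$ such that $p^mQ=0$ and $u^{p^m}$ acts trivially on $Q$. For large $n$, the group $\Gamma_n$ acts on $Q$ through powers of $u$. In particular, $u$ is an endomorphism of the $\Gamma_n$-module $Q$.

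A $1$-cocycle $f$ defines a homomorphism from $\Gamma_n$ to $Q\rtimes\langle u|_Q\rangle$, a group of exponent dividing $p^{2m}$. Since $[\Gamma_n,\Gamma_n]\subset\Gamma_n^{p^n}$, this homomorphism has abelian image once $n\ge2m$. Then $f(u\gamma)=f(\gamma u)$, that is,
$$(u-1)f(\gamma)=(\gamma-1)f(u).$$
So the endomorphism $u-1$ of $Q$ kills $H^1(\Gamma_n,Q)$. It clearly kills $H^0(\Gamma_n,Q)$.

The same argument applies to $Q^\vee$. By Poincaré duality [La], $u-1$ therefore kills $H^2(\Gamma_n,Q)$ and $H^3(\Gamma_n,Q)$ too. By Cayley–Hamilton, $\delta\in(u-1)\mathscr O_L[u]$ as an operator on $\sigma^+$. So $\delta$ kills $H^*(\Gamma_n,Q)$.

The $\varpi\delta$-torsion of the torsion module $H^j(\Gamma_n,\sigma/\sigma^+)$ is a quotient of $H^j(\Gamma_n,Q)$, so it is killed by $\delta$. This proves the claim.

Now fix $A$. By Shapiro's lemma, the group attached to $A$ and $\mathbf S(\sigma)$ in degree $i$ is the direct sum over $n\geq1$ of the finite groups
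$$\mathrm{Ext}^i_{Z\Gamma_0(p^n),\zeta}({}^{t^{-n}}\!A,\sigma/\sigma^+).$$
For all but finitely many $n$, the group $\Gamma_n$ acts trivially on ${}^{t^{-n}}\!A$ and the claim applies. The Hochschild–Serre spectral sequence for $\Gamma_n$ has four rows, so the $n$-th term is then killed by $\delta^4$. This bound does not depend on $A$. ∎

**Theorem 3.3.4.** *The representation $\hat\pi$ is almost admissible. Hence $\mathrm{Ext}^i_G(X,\hat\pi)$ is finite-dimensional for all $X\in\mathscr B$ and all $i$.*

*Proof. Case (cusp).* The representation $\pi^{\rm sm}$ is compactly induced from $KZ$ or from the normalizer of $\Gamma_0(p)$. So there is a smooth finite-dimensional $\sigma$ such that $\mathrm{ind}_{KZ}^G\sigma$ is either $\pi^{\rm sm}$ or the sum of $\pi^{\rm sm}$ and its unramified quadratic twist (see [CDN, §3]).

The Jacquet module of this induction vanishes, so $u$ fixes no nonzero vector of $\sigma$. As $u$ is unipotent on $W$, the same holds for $\sigma\otimes W$. By the Cartan decomposition, $\hat\pi|_{KZ}$ is a direct summand of $(\sigma\otimes W)\oplus\mathbf S(\sigma\otimes W)$. Lemma 3.3.3 applies.

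*Case (sp).* Root the tree at $v_0$ and put $D=\hat C^0$. Define continuous $KZ$-equivariant operators on $D$ by
$$\varphi f(v)=f(\text{parent of }v),\qquad \psi f(v)=\sum_{v'\text{ child of }v}f(v'),$$
with $\varphi f(v_0)=0$. Orienting the edges away from $v_0$ identifies $\hat C^1$ with $\{f\in D: f(v_0)=0\}$. Modulo equivariant operators of finite rank,
$$d=1-\varphi,\qquad\partial=1-\psi,\qquad\psi\varphi=p.$$

Let $\rho$ be the space of functions with sum zero on the $p$ neighbours of $v_0$ other than $t^{-1}v_0$. The element $u$ permutes these neighbours cyclically, so it fixes no nonzero vector of $\rho\otimes W$. Up to a finite-dimensional summand, $\ker\psi$ is $\mathbf S(\rho\otimes W)$. It is therefore almost admissible.

The image of $p-\varphi\psi$ lies in $\ker\psi$, up to a finite-dimensional space. Hence $\varphi\psi=p=\psi\varphi$ on $\mathbf H^i(D)$. In particular, $1-\varphi$ and $1-\psi$ commute on $\mathbf H^i(D)$.

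Their product is invertible, because $\partial d$ is injective with admissible cokernel. So $1-\varphi$ is invertible on every $\mathbf H^i(D)$. The first sequence in (6) now gives $\mathbf H^i(\hat\pi)=0$. ∎

### 3.4. Self-extensions of $\hat\pi$

**Proposition 3.4.1.** *The space $\mathrm{Ext}^i_G(\hat\pi,\hat\pi)$ is $L$ for $i=0,3$, and is zero otherwise.*

*Proof.* Case (sp) is treated in the appendix. In case (cusp), write $\pi^{\rm sm}=\mathrm{ind}_J^G\sigma$. By (2), we must compute $H^i(J/Z,(\sigma\otimes W)^*\otimes\hat\pi)$.

By the Mackey decomposition, the coefficient space is a completed direct sum of finite-dimensional representations $U_n$ of $J/Z$. Their algebraic direct sum is $(\sigma\otimes W)^*\otimes\pi$. The projections show that $\bigoplus_nH^i(J/Z,U_n)$ injects into the cohomology of the completed sum.

That cohomology is finite-dimensional by Theorem 3.3.4, so the coboundaries are closed in the Banach space of cocycles. Every cocycle is the limit of its truncations. The injection thus has dense image, and so it is bijective. Lazard's comparison theorem [La] now gives
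$$\mathrm{Ext}^i_G(\hat\pi,\hat\pi)=\big(H^i(\mathfrak{sl}_2,\mathrm{End}\,W)\otimes\mathrm{Hom}_L(\sigma,\pi^{\rm sm})\big)^J=H^i(\mathfrak{sl}_2,L).\qquad∎$$

## 4. Categorical Langlands functors

From now on the two cases are treated together. We identify $E$ with $H^0(\mathbf P,\mathscr O(1))$ in such a way that a vector vanishes at the line it spans.

### 4.1. The stalks of $\hat\pi$

**Lemma 4.1.1.** *Let $H,H'$ be finite-dimensional vector spaces and let $E\to\mathrm{Hom}(H,H')$ be linear. If every nonzero element of $E\otimes\bar L$ gives a bijection, then $H=H'=0$.*

*Proof.* The determinant is a binary form of degree $\dim H$ without nontrivial zeros. ∎

**Lemma 4.1.2.** *The objects $\hat\pi$ and $\Omega$ lie in $\mathscr C$. For each $x$, one has $\hat\pi_x\cong R_x/I_x$ for an ideal $I_x$. There is an isomorphism $R_x/I_x\cong\widehat{\mathscr O}_{\mathbf P,x}$ under which $a_x$ becomes the completed stalk of $E\otimes\mathscr O\to\mathscr O(1)$.*

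*Proof.* Let $\Pi$ be a simple object other than the $\Pi_x$. Then $\mathrm{Hom}_G(\Pi_x,\Pi)=\mathrm{Ext}^1_G(\Pi_x,\Pi)=0$ for all $x$. By (1), every nonzero $e\in E\otimes\bar L$ induces a bijection $\mathrm{Hom}_G(\Omega,\Pi)\otimes\bar L\to\mathrm{Hom}_G(\hat\pi,\Pi)\otimes\bar L$. Both spaces vanish by Lemma 4.1.1.

The module $\hat\pi_x$ is cyclic by (3) and (4). Choose a basis $e_0,e_1$ of $E$ with $e_0(x)\ne0$. By (1), the map $a(e_0)_x$ is an isomorphism. Put $z=a(e_0)_x^{-1}a(e_1)_x\in R_x/I_x$, and let $f$ be the minimal polynomial of $(e_1/e_0)(x)$.

If $x$ is rational, the stalk of (1) says that $f(z)$ is a nonzerodivisor generating the maximal ideal of $R_x/I_x$. The same follows for any $x$ by extending scalars to a splitting field of $f$. So the $f$-adic completion of the polynomial ring $L[z]$ maps isomorphically onto $R_x/I_x$. ∎

In particular, $I_x$ is generated by two members of a regular system of parameters of $R_x$.

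### 4.2. Sheaves on the projective line

By Beilinson's theorem, $D^b(\mathrm{Coh}\,\mathbf P)$ is the homotopy category of bounded complexes of sums of $\mathscr O$ and $\mathscr O(1)$. Represent $F\in\mathrm{Coh}(\mathbf P)$ by such a complex. Replace $\mathscr O$, $\mathscr O(1)$ and $e\in E$ by $\hat\pi$, $\Omega$ and $a(e)$. Let $\Phi(F)\in\mathscr C$ be the $H^0$ of the resulting complex.

By Lemma 4.1.2, the stalk $\Phi(F)_x$ is functorially the completed stalk $\hat F_x$. Hence $\Phi$ is exact. For $F$ of finite length supported at $x$, the morphism $\Phi(F)\to\iota_x(\hat F_x)$ given by (4) is an isomorphism, since it is one on all stalks.

**Lemma 4.2.1.** *To each $X\in\mathscr B$ one can attach coherent sheaves $T_jX$ on $\mathbf P$, zero for $j<0$, with exact sequences*
$$0\to\mathrm{Ext}^1_{\mathbf P}(T_{i-1}X,F)\to\mathrm{Ext}^i_G(X,\Phi F)\to\mathrm{Hom}_{\mathbf P}(T_iX,F)\to0\tag{7}$$
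*functorial in $X$ and $F$. The unit $X\to\Phi T_0X$ has stalks $X_x\to X_x/I_xX_x$.*

*Proof.* By Theorem 3.3.4 and (1), the spaces $\mathrm{Ext}^i_G(X,\hat\pi)$ and $\mathrm{Ext}^i_G(X,\Omega)$ are finite-dimensional. By (4), we have $\mathrm{Ext}^i_G(X,\Pi_x)=0$ for $i>3$. So they vanish for $i\geq5$, by (1) and Lemma 4.1.1.

Thus $F\mapsto\mathrm{Hom}_{D(\mathscr A_L)}(X,\Phi F)$ is a cohomological functor of finite type on $D^b(\mathrm{Coh}\,\mathbf P)$. On a smooth projective variety, such functors are representable [BV, Theorem 1.1]; the covariant case follows from the contravariant one by duality. Let $T_jX$ be the cohomology in degree $-j$ of the representing object. Since $\mathrm{Coh}(\mathbf P)$ is hereditary, we obtain (7), and (7) gives the vanishing for $j<0$.

Comparing (4) and (7) for $i=0$ and $F$ of finite length gives the last assertion. ∎

**Proposition 4.2.2.** *The functor $\Phi$ is fully faithful. Its essential image consists of the $X\in\mathscr C$ with $I_xX_x=0$ for all $x$, and these are exactly the closed subquotients of the $\hat\pi^{\oplus n}$. Every object of $\mathscr C$ is a finite successive extension of such objects.*

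*Proof.* By Lemma 4.2.1, the unit $X\to\Phi T_0X$ is surjective for $X\in\mathscr C$. It is an isomorphism exactly when all the $I_xX_x$ vanish. This applies to $X=\Phi F$. As $\Phi$ is exact and faithful, the counit $T_0\Phi F\to F$ is then an isomorphism as well.

This proves full faithfulness and the first description of the image. That description is stable under subquotients. Every coherent sheaf on $\mathbf P$ is a subquotient of some $\mathscr O^{\oplus n}$, which gives the second description.

For the last assertion, we use induction on the rank. The case of rank $0$ is clear. If $\mathrm{rk}\,X>0$, then $T_0X$ has infinite support, by Proposition 2.2.1(ii). So $\Phi T_0X$ has infinite length, and the kernel of the unit has smaller rank than $X$. ∎

### 4.3. Infinitesimal thickenings

Call $X\in\mathscr C$ *invertible of order $n$* if $X_x\cong R_x/I_x^{n+1}$ for every $x$. Thus $\hat\pi$ and $\Omega$ are invertible of order $0$.

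**Lemma 4.3.1.** *Let $X$ be invertible of order $n$.*

(i) *The $T_jX$ are vector bundles. The fibre of $T_1X$ at $x$ is $\mathrm{Tor}_1^{R_x}(X_x,L_x)$, functorially in $X$.*

(ii) *There is an extension $0\to\Phi T_1X\to X'\to X\to0$ with $X'$ invertible of order $n+1$.*

(iii) *Let $0\to\Phi F\to U'\to U\to0$ be exact in $\mathscr C$, with $\mathrm{Ext}^1_{\mathbf P}(T_0X,F)=0$. Then every morphism $X\to U$ lifts to a morphism $X'\to U'$.*

*Proof.* (i) By (4), the dimension of $\mathrm{Ext}^i_G(X,\Pi_x)$ over $L_x$ is the $i$-th Betti number of $R_x/I_x^{n+1}$. It does not depend on $x$. By (7), torsion in some $T_jX$ would make one of these dimensions jump. So the $T_jX$ are locally free, and
$$\mathrm{Hom}_{\mathbf P}(T_1X,L_x)=\mathrm{Ext}^1_G(X,\Pi_x)=\mathrm{Ext}^1_{R_x}(X_x,L_x).\tag{8}$$

(ii) Let $X'$ be given by a class in $\mathrm{Ext}^1_G(X,\Phi T_1X)$ which maps to the identity in (7). The stalk of this extension is the pushout of $0\to I_x^{n+1}\to R_x\to X_x\to0$ along a map
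$$h:I_x^{n+1}/I_x^{n+2}\to(\Phi T_1X)_x$$
of free $R_x/I_x$-modules. Composition with $h$ induces the bijection (8). So $h$ is an isomorphism modulo the maximal ideal, and hence an isomorphism. Therefore $X'_x\cong R_x/I_x^{n+2}$.

(iii) We have $T_0X'=T_0X$. The map $T_1X'\to T_1X$ is zero on every fibre, because $I_x^{n+2}\subset\mathfrak m_xI_x^{n+1}$. So it is zero. By (7), the obstruction to lifting lies in $\mathrm{Ext}^1_G(X,\Phi F)=\mathrm{Hom}(T_1X,F)$. It therefore vanishes in $\mathrm{Ext}^1_G(X',\Phi F)=\mathrm{Hom}(T_1X',F)$. ∎

Start from $P_0=\hat\pi$ and $Q_0=\Omega$, and choose $P_{n+1}=P_n'$ and $Q_{n+1}=Q_n'$ as in the lemma. Then $T_0P_n=\mathscr O$ and $T_0Q_n=\mathscr O(1)$. A basis of $E$ gives morphisms $a_1,a_2:P_0\to Q_0$.

The bundle $T_1P_0$ has rank $2$. Proposition 3.4.1 and (7), for $i=1,2$, give
$$\mathrm{Hom}(T_1P_0,\mathscr O)=\mathrm{Ext}^1(T_1P_0,\mathscr O)=0.$$
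Hence $T_1P_0\cong\mathscr O(1)^{\oplus2}$. We obtain morphisms $b_1,b_2:Q_0\to P_1$ whose images together generate the kernel of $P_1\to P_0$.

**Lemma 4.3.2.** *These morphisms lift to compatible systems $a_i:P_n\to Q_n$ and $b_i:Q_n\to P_{n+1}$.*

*Proof.* We show by induction on $n$ that the lifts exist up to level $n$ and that $T_1P_n$ is generated by global sections. This is known for $n=0$. Assume it for $n$, and consider the maps
$$(a_1,a_2):(T_1P_n)^{\oplus2}\to T_1Q_n,\qquad (b_1,b_2):(T_1Q_n)^{\oplus2}\to T_1P_{n+1}.$$

The first map is onto. Indeed, at each $x$ one of the $a_i$ is an isomorphism of stalks at level $0$, and hence at level $n$.

At $x$, the $b_i$ are multiplication by generators $\beta_1,\beta_2$ of $I_x$. So the fibre of the second map is
$$(\beta_1,\beta_2):(I_x^{n+1}/\mathfrak m_xI_x^{n+1})^{\oplus2}\to I_x^{n+2}/\mathfrak m_xI_x^{n+2},$$
which is also onto.

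Thus $T_1Q_n$ and $T_1P_{n+1}$ are generated by global sections. Hence $\mathrm{Ext}^1(\mathscr O,T_1Q_n)=0$ and $\mathrm{Ext}^1(\mathscr O(1),T_1P_{n+1})=0$. Lemma 4.3.1(iii) provides the lifts at level $n+1$. ∎

### 4.4. Proof of Theorem 1.3.1

Write $\mathbf Y$ as the quotient of $\{(a_1,a_2,b_1,b_2)\in\mathbf A^4:(a_1,a_2)\ne0\}$ by $\mathbf G_m$, acting with weights $(1,1,-1,-1)$. The zero section $\mathbf P$ is defined by $b_1=b_2=0$. The coordinates are morphisms
$$a_i:\mathscr O_{\mathbf Y}\to\mathscr O_{\mathbf Y}(1),\qquad b_i:\mathscr O_{\mathbf Y}(1)\to\mathscr O_{\mathbf Y}.$$
Their composites, together with the identities, span all morphisms among these two line bundles.

The bundle $\mathcal T=\mathscr O_{\mathbf Y}\oplus\mathscr O_{\mathbf Y}(1)$ is tilting (compare [VdB]). Indeed, it is the pullback of a generator along the affine map $\mathbf Y\to\mathbf P$, and $H^1(\mathbf Y,\mathscr O(m))=0$ for $m\ge-1$. Hence $D^b(\mathrm{Coh}\,\mathbf Y)$ is the bounded homotopy category of $\mathrm{add}\,\mathcal T$, the category of direct summands of the $\mathcal T^{\oplus n}$.

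**Theorem 4.4.1.** *The functor $\Phi$ extends to an equivalence $\Psi:\mathrm{Coh}_{\mathbf P}(\mathbf Y)\to\mathscr C$ which induces isomorphisms on all Ext groups.*

*Proof. Step 1: local rings.* Choose bases of the free $R_x$-modules $\varprojlim P_{n,x}$ and $\varprojlim Q_{n,x}$, which have rank one. The morphisms of Lemma 4.3.2 become elements $\alpha_1,\alpha_2,\beta_1,\beta_2$ of $R_x$. These define a morphism $\mathrm{Spec}\,R_x\to\mathbf Y$.

The $\beta_i$ generate $I_x$. Modulo $I_x$, the morphism is the one given by Lemma 4.1.2. So $\widehat{\mathscr O}_{\mathbf Y,x}\to R_x$ is onto. Both rings are regular of dimension $3$, so it is an isomorphism.

*Step 2: the functor.* Define an additive functor $\Psi_n:\mathrm{add}\,\mathcal T\to\mathscr C$ as follows. It sends $\mathscr O_{\mathbf Y}$ and $\mathscr O_{\mathbf Y}(1)$ to $P_n$ and $Q_n$. It sends the coordinates to the morphisms of Lemma 4.3.2, with $b_i$ followed by the projection $P_{n+1}\to P_n$.

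All relations between the coordinates are respected. Indeed, they can be checked on stalks, and there the recipe is pullback to $R_x/I_x^{n+1}$.

Represent $F\in\mathrm{Coh}_{\mathbf P}(\mathbf Y)$ by a bounded complex $V^\bullet$ in $\mathrm{add}\,\mathcal T$. The stalk of $H^0(\Psi_nV^\bullet)$ at $x$ is $\hat F_x/I_x^{n+1}\hat F_x$. A fixed power of the ideal of $\mathbf P$ kills $F$, so the projective system $H^0(\Psi_nV^\bullet)$ is eventually constant. Let $\Psi(F)$ be its eventual value.

Then $\Psi(F)_x=\hat F_x$, so $\Psi$ is exact. Since $\Psi_0V^\bullet=\Phi(V^\bullet|_{\mathbf P})$, the functor $\Psi$ extends $\Phi$.

*Step 3: Ext groups.* By Artin–Rees, $\mathrm{Ext}^i_{\mathbf Y}$ agrees with Yoneda Ext in $\mathrm{Coh}_{\mathbf P}(\mathbf Y)$. Fix $F$. Then $\Psi$ gives a morphism of $\delta$-functors of $F'$,
$$\gamma^i(F'):\mathrm{Ext}^i_{\mathbf Y}(F,F')\to\mathrm{Ext}^i_G(\Psi F,\Psi F').$$
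On sheaves $F'$ of finite length, both sides are effaceable, and $\gamma^0$ is bijective by (4). So all the $\gamma^i(F')$ are bijective for such $F'$.

Let $A^i_m$ and $B^i_m$ be the kernel and cokernel of $\gamma^i(\mathscr O_{\mathbf P}(m))$. They are finite-dimensional by (7). Let $e$ be a nonzero element of $E\otimes L'$, with $L'/L$ finite. It defines an injection $\mathscr O_{\mathbf P}(m)\otimes L'\to\mathscr O_{\mathbf P}(m+1)\otimes L'$ whose cokernel has finite length.

Regard $\gamma$ as a map between the two resulting long exact sequences. For a map of acyclic complexes, one has $H^j(\mathrm{coker})\cong H^{j+2}(\ker)$. After tensoring with $L'$, this says:

- $e:A^i_m\to A^i_{m+1}$ is onto;
- $e:B^{i-1}_m\to B^{i-1}_{m+1}$ is injective;
- the kernel of the first map is isomorphic to the cokernel of the second.

Thus $\dim A^i_m+\dim B^{i-1}_m$ is independent of $m$, and $\dim A^i_m$ is non-increasing in $m$. For large $m$, both maps are therefore bijective for every $e$. By Lemma 4.1.1, the spaces vanish for large $m$, and hence for all $m$.

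So $\gamma^i$ is bijective on the line bundles on $\mathbf P$ and on sheaves of finite length. Every $F'$ is a successive extension of these, and the five lemma gives the general case.

*Step 4: essential surjectivity.* By Step 3, the functor $\Psi$ is fully faithful and its essential image is stable under extensions. This image contains that of $\Phi$. By Proposition 4.2.2, it is all of $\mathscr C$. ∎

Together with Proposition 4.2.2, this proves Theorem 1.3.1.

## 5. Application

### 5.1. Proof of Theorem 1.4.1

By Proposition 4.2.2, the closed subrepresentations of $\hat\pi^{\oplus n}$ correspond to the coherent subsheaves of $\mathscr O_{\mathbf P}^{\oplus n}$. Put
$$N_D=\Phi(\mathscr O(-D)),\qquad \Pi_{x,n}=\Phi(\mathscr O/\mathfrak m_x^n).$$
Part (i) is the classification of the nonzero ideals of $\mathscr O_{\mathbf P}$. Part (ii) holds because line bundles on $\mathbf P$ are classified by their degree, and vector bundles on $\mathbf P$ are sums of line bundles.

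For (iii), a nonzero vector topologically generates some $N_D$. It maps to zero in $\Pi_x$ only if $x$ lies in the support of $D$. ∎

### 5.2. Extensions and duality

**Corollary 5.2.1.**

(i) *For $X,X'\in\mathscr C$ there are functorial isomorphisms $\mathrm{Ext}^i_G(X,X')\cong\mathrm{Ext}^{3-i}_G(X',X)^*$.*

(ii) *For a rational line $\mathscr L$, the spaces $\mathrm{Ext}^i_G(\Pi_{\mathscr L},\hat\pi)$ have dimensions $0,1,2,1$ for $i=0,1,2,3$. The class of (1) spans $\mathrm{Ext}^1_G(\Pi_{\mathscr L},\hat\pi)$.*

*Proof.* The smooth threefold $\mathbf Y$ has trivial canonical bundle. So (i) is Serre duality for sheaves with proper support.

In (ii), let $x$ be the point defined by $\mathscr L$. The groups are $\mathrm{Ext}^i_{R_x}(L,R_x/I_x)$, and the Koszul complex gives their dimensions. The sequence (1) is the image under $\Psi$ of $0\to\mathscr O_{\mathbf P}\to\mathscr O_{\mathbf P}(1)\to\mathscr O_{\mathbf P}/\mathfrak m_x\to0$, which does not split. ∎

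## Appendix. Self-extensions in the special case

We prove Proposition 3.4.1 in case (sp), with the notation of §3.2. For a Banach representation $X$ of $G$ with central character $\zeta$, put
$$\mathcal H^i(X)=\varinjlim_mH^i(K_m,W^*\otimes X).$$
This is a smooth representation of $G/Z$.

**Lemma A.1.** *The inclusion $S_r\subset S_0$ induces isomorphisms on all the $\mathcal H^i$.*

*Proof.* Fix $H=K_m$ with $m\ge2$, and put $\Lambda=\mathscr O_L[[H]][1/p]$. For any $\Lambda$-module $U$, write
$$H^i(U)=\mathrm{Ext}^i_\Lambda(L,U)=\mathrm{Tor}_{3-i}^\Lambda(L,U).$$
On Banach representations this is continuous cohomology [La]. It is finite-dimensional for $W^*\otimes S_0$, which is admissible. It is also finite-dimensional for $W^*\otimes S_r$, by (S1), (2) and Theorem 3.3.4. For these two spaces $U$, Hahn–Banach gives $H^i(U)^*=H^{3-i}(U^*)$.

Each orbit of $H$ on $\mathbf P^1(\mathbb Q_p)$ is a copy of $\mathbb Z_p$ on which some unipotent element $u'\in H$ acts as translation by $1$. On this orbit, $u'-1$ shifts Mahler coefficients, and it multiplies Amice transforms by the variable, up to a unit.

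A continuous function is of class $\mathcal C^r$ exactly when its Mahler coefficients are $o(n^{-r})$. A distribution extends to $\mathcal C^r$ exactly when the coefficients of its Amice transform are $O(n^r)$ [Co4]. So $u'-1$ is injective on the summands of $S_0/S_r$ and of $S_{\rm an}^*/S_r^*$ attached to this orbit. Since $u'$ is unipotent on $W$, we get
$$H^0(W^*\otimes S_0/S_r)=0,\qquad H^0(W\otimes S_{\rm an}^*/S_r^*)=0.\tag{9}$$

Now consider the maps
$$H^j(W\otimes S_0^*)\to H^j(W\otimes S_r^*)\to H^j(W\otimes S_{\rm an}^*).$$
By [ST, Theorems 5.2 and 7.1], the distribution algebra $D(H)$ is flat over $\Lambda$, and
$$L\otimes_\Lambda D(H)=L,\qquad D(H)\otimes_\Lambda(W\otimes S_0^*)=W\otimes S^*_{\rm an}.$$
So the composite is bijective for all $j$. By (9), the second map is injective for $j\le1$. Hence the first map is injective for all $j$ and bijective for $j\le1$.

Dually, $H^i(W^*\otimes S_r)\to H^i(W^*\otimes S_0)$ is onto for all $i$ and bijective for $i\ge2$. By (9), it is injective for $i\le1$. ∎

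Let $\mathfrak b$ be the Lie algebra of $B/Z$. By the theorems of Shapiro and Lazard, $\mathcal H^i(S_0)$ is the smooth induction of $H^i(\mathfrak b,W^*\otimes\eta)$.

The cohomology of the nilradical of $\mathfrak b$ with coefficients in $W^*\otimes\eta$ is the trivial character in degree $0$, and a character of weight $-2k-2$ in degree $1$. So $H^i(\mathfrak b,W^*\otimes\eta)$ is the trivial character for $i=0,1$, and is zero otherwise.

Moreover, $\mathcal H^i(W)=H^i(\mathfrak{sl}_2,L)$. Let $\mathcal I$ be the space of locally constant functions on $\mathbf P^1(\mathbb Q_p)$. Lemma A.1 and $\hat\pi=S_r/W$ give
$$\mathcal H^0(\hat\pi)=\mathrm{St},\qquad\mathcal H^1(\hat\pi)=\mathcal I,\qquad\mathcal H^2(\hat\pi)=\mathbf 1,\qquad\mathcal H^i(\hat\pi)=0\quad(i\geq3).$$

Write $C^j=C^j_{\rm sm}\otimes W$. Then $C^0_{\rm sm}\to C^1_{\rm sm}$ is a projective resolution of $\mathrm{St}$ among smooth representations of $G/Z$. By (2), we have $\mathrm{Ext}^i_G(\hat C^j,\hat\pi)=\mathrm{Hom}_G(C^j_{\rm sm},\mathcal H^i(\hat\pi))$. This identification is compatible with $d$, since it is given by restricting a class along the maps $W\to\hat C^j$ defined by the vectors of $C^j_{\rm sm}$. So (6) gives exact sequences
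$$0\to\mathrm{Ext}^1_{\rm sm}(\mathrm{St},\mathcal H^{i-1}(\hat\pi))\to\mathrm{Ext}^i_G(\hat\pi,\hat\pi)\to\mathrm{Hom}_G(\mathrm{St},\mathcal H^i(\hat\pi))\to0.$$

The smooth Ext groups for $G/Z$ are classical:

- $\mathrm{Ext}^*_{\rm sm}(\mathrm{St},\mathrm{St})$ is $L$, in degree $0$;
- $\mathrm{Ext}^*_{\rm sm}(\mathrm{St},\mathcal I)=0$, because the Jacquet module of $\mathrm{St}$ is a nontrivial character;
- $\mathrm{Ext}^*_{\rm sm}(\mathrm{St},\mathbf 1)$ is $L$, in degree $1$.

Hence $\mathrm{Ext}^i_G(\hat\pi,\hat\pi)$ is $L$ for $i=0,3$, and is zero otherwise. ∎
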